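\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{corollary}[equation]{Corollary}
\theoremstyle{definition}
\newtheorem{sub}[equation]{}
\newtheorem{definition}[equation]{Definition}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\fS}{\mathfrak{S}}
\newcommand{\fM}{\mathfrak{M}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\rb}{\overline{\rho}}
\newcommand{\Mat}{\operatorname{Mat}}
\newcommand{\Wr}{\operatorname{Wr}}
\newcommand{\GL}{\operatorname{GL}}

\title[Schubert calculus in crystalline deformation rings]{Schubert calculus in crystalline deformation rings and applications to Breuil--M\'ezard over ramified fields}
\author{Claude}
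\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $K/\mathbb{Q}_p$ be a ramified extension. We compute crystalline deformation rings at general points of lowest alcove components of the Emerton--Gee stack for $\GL_n$, with no bound on the ramification degree. These rings are cut out by Schubert conditions, one at each conjugate of a uniformiser. For Hodge types in a range independent of $K$ we deduce that the special fibre of the crystalline stack is the sum of these components with Littlewood--Richardson multiplicities. This proves the corresponding cases of the Breuil--M\'ezard conjecture and identifies each Breuil--M\'ezard cycle involved with a single reduced component.
\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

The Breuil--M\'ezard conjecture predicts that multiplicities in the special fibre of a crystalline deformation ring are governed by a representation of $\GL_n(\cO_K)$. When $K/\mathbb{Q}_p$ has ramification degree $e\geq 2$ this representation reduces to a tensor product, and so Littlewood--Richardson coefficients should appear. Bartlett \cite{Bar23} and Pham--Yin \cite{PY} found these coefficients by computing the classes of degenerating products of flag varieties. Their methods need $e(n-2)<p$ and describe special fibres. Here we compute the deformation rings themselves at general points, for every $e\geq 2$. The coefficients then appear as intersection numbers of Schubert varieties.

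We prove two main theorems. Let $\cO$ be a large coefficient ring with uniformiser $\varpi$ and residue field $\F$, and let $J$ be the set of embeddings into $\F$ of the residue field of $K$. Write $\kappa\mid j$ if the embedding $\kappa:\cO_K\to\cO$ induces $j\in J$, and set $\pi_\kappa=\kappa(\pi)$ for a fixed uniformiser $\pi$. Let $n\geq2$, and call a partition $\lambda=(\lambda_1\geq\dots\geq\lambda_n\geq0)$ \emph{small} if $\lambda_1\leq p-n-1$. Up to a twist, every regular Hodge type has the form
$$
\mu_\kappa=\lambda_\kappa+\eta,\qquad \eta=(n-1,\dots,1,0),
$$
for partitions $\lambda_\kappa$. For a tuple of partitions $\sigma=(\sigma_j)_{j\in J}$ put
$$
c_\sigma=\prod_{j\in J}\Big[\bigotimes_{\kappa\mid j}V(\lambda_\kappa):V(\sigma_j)\Big],
$$
where $V(\lambda)$ is the irreducible representation of $\GL_n$ of highest weight $\lambda$ in characteristic zero.

A tuple $\sigma$ of small partitions labels an irreducible component $\cX_\sigma$ of the reduced Emerton--Gee stack. A dense set of its points are \emph{maximally ramified of weight $\sigma$}. This means that they are upper triangular with diagonal characters $\chi_a$ prescribed on inertia by $\sigma$, that $\chi_a/\chi_b$ is neither trivial nor cyclotomic for $a\neq b$, and that each superdiagonal extension class avoids $|J|$ explicit hyperplanes (Definition~\ref{def-maxram}). Let $R^\mu_{\rb}$ be the framed crystalline deformation ring of Hodge type $\mu$.

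On the geometric side, let $\operatorname{Gr}$ be the grassmannian over $\cO$ of $n$-dimensional spaces of polynomials of degree $<p$. Let $\Omega_\lambda(z)\subset\operatorname{Gr}$ be the Schubert variety of spaces whose orders of vanishing at $z$ are at least $\lambda+\eta$. Define $\Omega_\mu\subset\prod_J\operatorname{Gr}$ as the closure of the generic fibre of $\prod_j\bigcap_{\kappa\mid j}\Omega_{\lambda_\kappa}(\pi_\kappa)$.

\begin{theorem}\label{thmA}
Suppose that the $\lambda_\kappa$ and $\sigma_j$ are small, with $|\sigma_j|=\sum_{\kappa\mid j}|\lambda_\kappa|$, and let $\rb$ be maximally ramified of weight $\sigma$. Then $R^\mu_{\rb}\neq0$ if and only if $c_\sigma\neq0$. In this case:
\begin{enumerate}
\item A power series ring over $R^\mu_{\rb}$ is finite over a formally smooth $\cO$-algebra, and is locally free of rank $c_\sigma$ over it after inverting $p$. The ring $(R^\mu_{\rb}/\varpi)_{\operatorname{red}}$ is formally smooth, and $R^\mu_{\rb}/\varpi$ has length $c_\sigma$ at its generic point.
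\item If $\sum_{\kappa\mid j,\,\lambda_\kappa\neq0}\mu_{\kappa,1}\leq p-1$ for each $j$, then there is a point $X\in\Omega_\mu(\F)$ and an isomorphism
$$
R^\mu_{\rb}[[t_1,\dots,t_a]]\cong\widehat{\cO}_{\Omega_\mu,X}[[t'_1,\dots,t'_b]].
$$
\item Suppose that $K$ is tamely ramified and that at most two $\lambda_\kappa$ above each $j$ are non-zero. If $p$ exceeds a bound depending only on $n$ and these partitions then, after enlarging $\cO$, the ring $R^\mu_{\rb}$ has exactly $c_\sigma$ irreducible components and each is formally smooth over $\cO$.
\end{enumerate}
\end{theorem}

Without the bound in (2) the ring is given by the same equations, with $\frac{d}{du}$ replaced by a connection congruent to it modulo $u^{p-1}$. See Theorem~\ref{thm-model}.

The second theorem concerns all residual representations. Let $\cX^\mu$ be the crystalline Emerton--Gee stack of Hodge type $\mu$.

\begin{theorem}\label{thmB}
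Suppose that $\sum_{\kappa\mid j}\lambda_{\kappa,1}\leq p-n-1$ for each $j$. Then, as cycles of dimension $[K:\mathbb{Q}_p]\binom n2$,
$$
[\cX^\mu\otimes_\cO\F]=\sum_\sigma c_\sigma[\cX_\sigma].
$$
\end{theorem}

In this range the $V(\sigma_j)$ stay irreducible modulo $p$, so $c_\sigma$ is the multiplicity of a Serre weight. Write $\widetilde\sigma$ for any Hodge type with $\lambda_\kappa=\sigma_j$ for one $\kappa\mid j$ and $\lambda_\kappa=0$ for the others.

\begin{corollary}\label{corC}
Let $\mu$ be as in Theorem~\ref{thmB} and let $\rb:G_K\to\GL_n(\F)$ be any continuous representation.
\begin{enumerate}
\item One has $[R^\mu_{\rb}/\varpi]=\sum_\sigma c_\sigma[R^{\widetilde\sigma}_{\rb}/\varpi]$.
\item For small $\sigma$, the representation $\rb$ has a crystalline lift of Hodge type $\widetilde\sigma$ if and only if it lies on $\cX_\sigma$. In particular, this does not depend on the choice of $\widetilde\sigma$.
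\item If every $c_\sigma\leq1$ then $R^\mu_{\rb}/\varpi$ is generically reduced.
\end{enumerate}
\end{corollary}

The proof of Theorem~\ref{thmA} has three ingredients.
\begin{itemize}
\item For maximally ramified $\rb$ there is a Breuil--Kisin module $\fM_0$ on which the leading term of the Galois action is a regular nilpotent operator. This forces $\fM_0$ to lie inside every other candidate lattice. Hence Kisin's resolution of $R^\mu_{\rb}$ is an isomorphism, however large $e$ is.
\item The Breuil--Kisin module of every lift then has a cyclic vector for its monodromy operator. Let $y$ be the coordinates of this vector in a basis of $\varphi^*\fM$. The matrix of Frobenius is essentially the Wronskian matrix of $y$, and the monodromy operator is recovered from it by a contraction. What remains of crystallinity is that $y$ has orders of vanishing $\mu_\kappa$ at $\pi_\kappa$.
\item Modulo $\varpi$ the points $\pi_\kappa$ collide, and $y$ has orders of vanishing $\sigma+\eta$ at zero. A slice transverse to this last condition deforms to the Schubert cell dual to $\sigma$, which meets the other conditions in $c_\sigma$ points.
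\end{itemize}
For Theorem~\ref{thmB} we also have to exclude all other components. The minimality of $\fM_0$, applied in rank two, does this.

\subsection*{Additional remarks}
\begin{itemize}
\item We do not prove the Breuil--M\'ezard conjecture in general. We treat only $\GL_n$, and our bound stops one step short of the open lowest alcove because we use strongly divisible modules. For larger weights one must also consider lattices other than $\fM_0$, which need not have cyclic vectors.
\item Mukhin--Tarasov--Varchenko \cite{MTV} identify the ring of functions on the finite intersection above with the algebra of Gaudin Hamiltonians acting on the multiplicity space of $V(\sigma_j)$. So the finite algebra in Theorem~\ref{thmA}(1) is, after inverting $p$, a flat deformation of an algebra of operators on the space whose dimension the conjecture predicts.
\end{itemize}

\subsection*{Connections to previous work}
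Identities like Corollary~\ref{corC}(1) were first studied for $\GL_2$ in \cite{Bar21}. For split reductive groups, \cite{Bar23} proves one inequality when $\sum_{\kappa\mid j}(\mu_{\kappa,1}-\mu_{\kappa,n})\leq p$, and \cite{PY} proves equality with $p$ replaced by essentially $p+e-1$. When $n=2$ the latter range is slightly larger than ours. When $n\geq3$ it is empty for large $e$.

Two earlier works allow arbitrary ramification in higher dimension. Boxer, Calegari, Gee, Newton and Thorne \cite[\S2]{BCGNT} prove generic reducedness when all $\lambda_\kappa$ vanish. We take from them the strategy of working at general points of the Emerton--Gee stack and reducing to rank two. Bartlett, Le Hung and Levin \cite{BLL} prove the conjecture for $n=3$, all $\lambda_\kappa=0$ and all inertial types, using a truncated monodromy operator as we do. For Breuil--M\'ezard cycles in dimension two see \cite{CEGS}, and for generic weights over unramified fields see \cite{LLLM,FLH}. Our rank two calculations are close to those of \cite{GLS14,GLS15}.

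The collision of osculating Schubert varieties, controlled by the Wronskian, goes back to Eisenbud--Harris \cite{EH}. Our use of cyclic vectors was suggested by the theory of opers without monodromy \cite{FG}.

\part{Degenerating intersections of Schubert varieties}

\section{Notation}

\begin{sub}
Let $\cO$ be the ring of integers in a finite extension $L/\mathbb{Q}_p$. In this part $J$ is any finite set. For each $j\in J$ we are given finitely many indices $\kappa\mid j$ and pairwise distinct elements $\pi_\kappa\in\varpi\cO$. Fix small partitions $\lambda_\kappa$ and $\sigma_j$ with $|\sigma_j|=\sum_{\kappa\mid j}|\lambda_\kappa|$, and set
$$
\mu_\kappa=\lambda_\kappa+\eta,\qquad o_j=\sigma_j+\eta,\qquad E_j=\prod_{\kappa\mid j}(u-\pi_\kappa).
$$
All entries of $\mu_\kappa$ and $o_j$ lie in $[0,p-2]$. We drop the index $j$ when working with one $j$ at a time. The \emph{vanishing sequence} of a vector of $n$ independent power series over a field is the decreasing list of the $n$ orders of vanishing which occur in their span.
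\end{sub}

\begin{definition}\label{def-pair}
A \emph{pair} over a $p$-adically complete $\cO$-algebra $A$ consists, for each $j$, of a column $y\in A[[u]]^n$ and a connection $\nabla=\frac{d}{du}+u^{p-1}N$ with $N\in\Mat(A[[u]])$. Put
$$
\Wr=\det(y,\nabla y,\dots,\nabla^{n-1}y),\qquad U(y,N)=(y,E\nabla y,\dots,E^{n-1}\nabla^{n-1}y).
$$
The pair satisfies the \emph{Schubert conditions} if, for all $\kappa\mid j$ and $1\leq a\leq n$, the minors of size $n-a+1$ of
$$
(y,\nabla y,\dots,\nabla^{\mu_{\kappa,a}-1}y)|_{u=\pi_\kappa}
$$
vanish. It is \emph{normalised} if the coefficient of $u^{o_b}$ in $y_a$ is $1$ for $a=b$ and $0$ otherwise. Its \emph{lower coefficients} are then the coefficients $s_{a,i}$ of $u^i$ in $y_a$ with $i<o_a$ and $i\notin\{o_1,\dots,o_n\}$. There are $|\sigma_j|$ of them for each $j$.
\end{definition}

\begin{sub}\label{sub-schubert}
The Schubert conditions are invariant under a constant change of basis. If $A$ is local and $y$ has vanishing sequence $o$ over the residue field, a unique such change normalises the pair.

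The condition at $\kappa$ is empty if $\lambda_\kappa=0$. Where the matrix $(\nabla^iy|_{u=\pi_\kappa})_{0\leq i<p}$ has rank $n$, its row span is a point of a grassmannian, and the condition is the pullback of the Schubert variety indexed by $\lambda_\kappa$. This variety is Cohen--Macaulay of codimension $|\lambda_\kappa|$. The pullback of a product of such varieties to a regular scheme has at most the expected codimension, and is Cohen--Macaulay when equality holds. For these facts and for Schubert calculus see \cite[Chapter 14]{Ful}.
\end{sub}

\section{Wronskians}

\begin{lemma}\label{lem-vand}
Take a pair over an $\F$-algebra with $u^{d_a}\mid y_a$ and $d_a\leq p$. Then the $a$-th entry of every $u^i\nabla^iy$ is divisible by $u^{d_a}$. Thus
$$
(y,u\nabla y,\dots,u^{n-1}\nabla^{n-1}y)=\operatorname{diag}(u^{d_a})P
$$
with $P$ integral, and $\Wr$ has order at least $\sum d_a-\binom n2$. If the $d_a$ are distinct and $<p$, and each $y_a/u^{d_a}$ is a unit, then $P$ is invertible and equality holds. The same is true over an $L$-algebra when $N=0$, with no bound on the $d_a$.
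\end{lemma}
\begin{proof}
Since $u^i\nabla^i=\prod_{l<i}(u\nabla-l)$, we have $u^i\nabla^iy\equiv u^iy^{(i)}$ modulo $u^p$. This gives the divisibility. In the second case $P(0)$ is, up to scaling its rows by units, the matrix with entries $d_a(d_a-1)\cdots(d_a-i+1)$. Its determinant is a non-zero Vandermonde determinant.
\end{proof}

\begin{lemma}\label{lem-order}
For a normalised pair over a field of characteristic $p$ the order of $\Wr$ is at most $|\sigma_j|$. Equality holds if and only if the lower coefficients vanish.
\end{lemma}
\begin{proof}
An element of the span of the $y_a$ is determined by its coefficients in degrees $o_1,\dots,o_n$. So the vanishing sequence $d$ satisfies $d_a\leq o_a$. By Lemma~\ref{lem-vand} the order of $\Wr$ is at most $|\sigma_j|$, with equality exactly when $d=o$. An element of order $o_a$ is a combination of $y_1,\dots,y_a$ which involves $y_a$. Induction on $a$ now shows that $d=o$ if and only if each $y_a$ has order $o_a$.
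\end{proof}

\begin{lemma}\label{lem-exact}
Let $A$ be Noetherian and $\cO$-flat, and take a normalised pair over $A$ satisfying the Schubert conditions. Then the lower coefficients are nilpotent modulo $\varpi$. At each point of $\operatorname{Spec}A[\frac1p]$ the vanishing sequence of $y$ at $\pi_\kappa$, computed in a horizontal basis, is exactly $\mu_\kappa$.
\end{lemma}
\begin{proof}
Perform Weierstrass division of $\Wr$ by $\prod_{\kappa\mid j}(u-\pi_\kappa)^{|\lambda_\kappa|}$. At a point of characteristic zero the Schubert conditions say that the vanishing sequence at $\pi_\kappa$ is at least $\mu_\kappa$. So $\Wr$ vanishes there to order at least $|\lambda_\kappa|$, with equality only if the sequence is $\mu_\kappa$. As $A$ is flat, the remainder of the division is nilpotent.

It follows that $\Wr$ has order at least $|\sigma_j|$ at each point of characteristic $p$. Lemma~\ref{lem-order} gives the first claim, and shows that the quotient of the division is a unit. This gives the second claim.
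\end{proof}

The next lemma connects the Schubert conditions to Breuil--Kisin modules. A matrix \emph{has type $\mu$} if, for each $\kappa$, its image over $A[\frac1p][[u-\pi_\kappa]]$ equals $\operatorname{diag}((u-\pi_\kappa)^{\mu_{\kappa,a}})$ up to invertible matrices on either side.

\begin{lemma}\label{lem-criterion}
Let $A$ be a finite flat local $\cO$-algebra. Take a pair over $A$ for which $y$ has vanishing sequence $o$ over the residue field, and write $U=U(y,N)$. The following are equivalent.
\begin{enumerate}
\item The pair satisfies the Schubert conditions.
\item $U$ has type $\mu$, and $E^{p-2}U^{-1}$ and $EU^{-1}\nabla U$ have entries in $A[[u]]$.
\end{enumerate}
\end{lemma}
\begin{proof}
Fix $\kappa$, put $t=u-\pi_\kappa$, and use a horizontal basis over $A[\frac1p][[t]]$. The column span $M$ of $U$ is generated by the $t^iy^{(i)}$ with $i<n$.

Assume (1). By Lemma~\ref{lem-exact} the resulting $A[\frac1p]$-point of the Schubert variety lies in the open cell. So, after a constant change of basis, $y_a$ is a unit times $t^{\mu_{\kappa,a}}$. Lemma~\ref{lem-vand} gives $M=\bigoplus_a t^{\mu_{\kappa,a}}A[\frac1p][[t]]$. Hence $U$ has type $\mu$, and the two matrices in (2) have no pole at any $\pi_\kappa$. Divisibility by a distinguished polynomial can be tested after inverting $p$, since $A$ is flat. Comparing degrees over the residue field shows that $\det U$ is a unit times $\prod(u-\pi_\kappa)^{|\mu_\kappa|}$, and (2) follows.

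Assume (2). Then $M$ is stable under $t\frac{d}{dt}$, so $M=\prod_it^iF_i$ for submodules $F_i\subset A[\frac1p]^n$. From the generators of $M$ we see that $F_i$ is spanned by the Taylor coefficients of $y$ in degrees $\leq i$. Since $U$ has type $\mu$, the module $F_{\mu_{\kappa,a}-1}$ is a direct summand of rank $n-a$. This is (1).
\end{proof}

\section{Multiplicities}

Let $\Lambda$ be a power series ring over $\cO$. Consider a normalised pair over $\Lambda[[s]]$ whose lower coefficients are the variables $s=(s_{j,a,i})$. Let $B$ be the largest $\cO$-flat quotient of $\Lambda[[s]]$ over which the Schubert conditions hold. Write $y^0$ for the vector of polynomials $y^0_a=u^{o_a}+\sum_is_{a,i}u^i$.

\begin{theorem}\label{thm-degree}
The ring $B$ is finite over $\Lambda$, and $B[\frac1p]$ is locally free of rank $c_\sigma$ over $\Lambda[\frac1p]$. If $c_\sigma\neq0$ then $(B/\varpi)_{\operatorname{red}}=\Lambda/\varpi$, and $B/\varpi$ has length $c_\sigma$ at its generic point.
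\end{theorem}
\begin{proof}
\emph{Step 1.} Let $\Lambda'$ be the $\mathfrak m_\Lambda$-adic completion of $\Lambda[z]$. The vector $y^0+z(y-y^0)$ and the matrix $zN$ form a normalised pair over $\Lambda'[[s]]$. Let $B'$ be the corresponding flat quotient. By Lemma~\ref{lem-exact} the variables $s$ are nilpotent in $B/\varpi$ and in $B'/\varpi$. So $B$ is finite over $\Lambda$ and $B'$ is finite over $\Lambda'$. The fibre of $B'[\frac1p]$ at $z=1$ is $B[\frac1p]$.

\emph{Step 2.} The ring $\Lambda'[[s]][\frac1p]$ is regular, and all its maximal ideals have height $\dim\Lambda'[\frac1p]+\sum_\kappa|\lambda_\kappa|$. By Lemma~\ref{lem-exact} the discussion in~\ref{sub-schubert} applies around $\operatorname{Spec}B'[\frac1p]$. Finiteness shows that this subscheme has the expected codimension, so it is Cohen--Macaulay and flat over the regular domain $\Lambda'[\frac1p]$. We may therefore compute its rank at a point with $z=0$. There the pair is $(y^0,\frac{d}{du})$, and we can treat each $j$ separately.

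\emph{Step 3.} The Wronskian of $y^0$ is a polynomial of degree $|\sigma_j|$ with unit leading coefficient. Its other coefficients are homogeneous if $s_{a,i}$ is given weight $o_a-i$. By Lemma~\ref{lem-order} their only common zero in characteristic $p$ is $s=0$. So $\cO[s]$ is finite over the subring they generate. The Schubert conditions force the Wronskian to be a unit times $\prod(u-\pi_\kappa)^{|\lambda_\kappa|}$. Hence they cut out a finite subscheme $Y\subset\operatorname{Spec}L[s]$ on which $s$ is topologically nilpotent. The rank we want is the length of $Y$.

Now $\operatorname{Spec}L[s]$ is the cell in $\operatorname{Gr}$ of spaces with degrees $o_1,\dots,o_n$. Its closure is the Schubert variety dual to $\Omega_{\sigma_j}$. On the boundary the Wronskian is non-zero of degree $<|\sigma_j|$, so the boundary misses $\bigcap_\kappa\Omega_{\lambda_\kappa}(\pi_\kappa)$. Thus $Y$ is a proper intersection of Cohen--Macaulay subvarieties of $\operatorname{Gr}$. Its length is their intersection number, which is the multiplicity of $V(\sigma_j)$ in $\bigotimes_{\kappa\mid j}V(\lambda_\kappa)$.

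\emph{Step 4.} If $c_\sigma\neq0$ then $\Lambda\to B$ is finite and injective. As $s$ is nilpotent modulo $\varpi$ we get $(B/\varpi)_{\operatorname{red}}=\Lambda/\varpi$. The localisation of $B$ at the prime $\varpi\Lambda$ is free of rank $c_\sigma$ over a discrete valuation ring, which gives the length.
\end{proof}

\begin{proposition}\label{prop-split}
Suppose that for each $j$ there is a $\pi_j\in\varpi\cO$ such that the $\pi_\kappa/\pi_j$ are integral with distinct residues $z_\kappa$. Let $\overline Y\subset\operatorname{Spec}\F[s]$ be cut out by the Schubert conditions on $(y^0,\frac d{du})$ at the points $z_\kappa$. If $\overline Y$ consists of reduced $\F$-points then $B$ has exactly $c_\sigma$ irreducible components, each isomorphic to $\operatorname{Spec}\Lambda$.
\end{proposition}
\begin{proof}
Since all degrees are $<p$, Step 3 above also shows that $\overline Y$ has length $c_\sigma$. Substitute $u=\pi_ju'$ and $s_{a,i}=\pi_j^{o_a-i}s'_{a,i}$, and divide $y_a$ by $\pi_j^{o_a}$. The $(a,b)$ entry of the connection matrix acquires a factor $\pi_j^{p+o_b-o_a}$. So modulo $\varpi$ the pair becomes $(y^0,\frac{d}{du'})$.

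Let $B''$ be the quotient of the $\mathfrak m_\Lambda$-adic completion of $\Lambda[s']$ by the rescaled Schubert conditions. It is finite over $\Lambda$ with closed fibre $\overline Y$, and is flat as in Step 2. Hence $B''=\Lambda^{c_\sigma}$. The map $B\to B''$ is surjective after inverting $p$, and so becomes an isomorphism by Theorem~\ref{thm-degree}.
\end{proof}

Finally, we remove the connection when the conditions involve few derivatives.

\begin{proposition}\label{prop-gauge}
Take a pair over a power series ring $\mathcal A$ over $\cO$. Assume that $y$ has vanishing sequence $o$ over $\F$, and that its coefficients in degrees $<p$ are, up to adding constants, part of a system of coordinates on $\mathcal A$. Suppose that each
$$
H_j=\prod_{\kappa\mid j,\ \lambda_\kappa\neq0}(u-\pi_\kappa)^{\mu_{\kappa,1}}
$$
has degree $D_j\leq p-1$. Then the largest flat quotient of $\mathcal A$ satisfying the Schubert conditions is zero or is a power series ring over a completed local ring of $\Omega_\mu$.
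\end{proposition}
\begin{proof}
We solve $G'\equiv u^{p-1}GN$ modulo $H$ for a matrix $G=1+\sum_{i=1}^{D}G_iu^i$. Over $\mathcal A/\varpi$ the equation reads $G'\equiv0$ modulo $u^D$. Its only solution is $G=1$, and its linearisation is invertible because $D<p$. Hensel's lemma gives a solution over $\mathcal A$ with $G\equiv1$ modulo $\varpi$.

At $u=\pi_\kappa$ with $\lambda_\kappa\neq0$ we have $(Gy)^{(i)}=G\nabla^iy$ for $i<\mu_{\kappa,1}$. Let $\widetilde y$ be the remainder of $Gy$ modulo $u^{p-D}H$. The Schubert conditions on $(y,\nabla)$ are then those on $(\widetilde y,\frac d{du})$. Modulo $\varpi$ the vector $\widetilde y$ is the truncation of $y$ below degree $p$. So the span of its entries defines a formally smooth map $\operatorname{Spf}\mathcal A\to\prod_J\operatorname{Gr}$. Passing to the largest flat quotient commutes with flat base change, and the result follows.
\end{proof}

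\part{Crystalline deformation rings and their cycles}

\section{Notation}

\begin{sub}
We now fix the following.
\begin{itemize}
\item $K/\mathbb{Q}_p$ has residue field $k$ of degree $f$ and ramification degree $e\geq2$. The uniformiser $\pi$ has Eisenstein polynomial $E$, and $K_\infty=K(\pi^{1/p^\infty})$. We assume $2\leq n\leq p-1$. The cyclotomic character has Hodge--Tate weight $1$ and reduction $\omega$. (This sign is opposite to that of \cite{EG}.)
\item We put $\fS_A=(W(k)\otimes_{\Z_p}A)[[u]]=\prod_JA[[u]]$ and identify $J=\Z/f$ so that $\varphi(w)_j=w_{j-1}(u^p)$. For $d\in\Z^J$ we have $\varphi(u^d)=u^{Fd}$, where $(Fd)_j=pd_{j-1}$. Write
$$
\widehat d=(F-1)^{-1}d=\sum_{i\geq1}F^{-i}d\in\Z_{(p)}^J.
$$
Inequalities between tuples are componentwise. The map $d\mapsto\widehat d$ preserves them, and divides constant tuples by $p-1$.
\item For a representation $\rho$ of $G_K$, we write $D(\rho)$ for the covariant \'etale $\varphi$-module of $\rho|_{G_{K_\infty}}$. If $\mathbf m$ is a basis of a lattice $\fM\subset D(\rho)$, its \emph{matrix} $C$ is defined by $\mathbf m=\varphi(\mathbf m)C$. We call $\fM$ \emph{effective} if $C$ is integral, that is, if $\fM$ lies in the span $\fM^\varphi$ of $\varphi(\fM)$.
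\item The ring $\cR=\cO_{\mathbb C_p^\flat}\otimes_{\F_p}\F$ is a faithfully flat $\fS_\F$-algebra via $u=\pi^\flat$. It is a product of valuation rings, permuted cyclically by $\varphi$, and we normalise each valuation by $v(u)=1$. Fix $\tau$ in wild inertia with $\tau(\pi^{1/p})\neq\pi^{1/p}$. Put $\epsilon=\tau(u)/u$, $x=u(\epsilon^{1/p}-1)$ and $\delta=e/(p-1)$, so that
$$
v(x)=\delta+1,\qquad v(\epsilon-1)=\delta+e=p\delta.
$$
\item $S$ is the $p$-adically completed divided power envelope of $W(k)[u]$ along $E$, and $S_A=S\otimes_{\Z_p}A$. It is the direct sum of $\operatorname{Fil}^pS$ and the polynomials of degree $<ep$. The element $\gamma=p/\varphi(E)$ is a unit of $S$, and $\varphi_{p-1}=\varphi/p^{p-1}$ maps $\operatorname{Fil}^pS$ into $S$.
\end{itemize}
\end{sub}

\section{Crystalline Breuil--Kisin modules}

\begin{sub}\label{sub-kisin}
Let $A$ be finite flat over $\cO$, and let $\rho$ be crystalline over $A$ of Hodge type $\mu$ with non-negative entries. Kisin \cite{Kis06} attaches to $\rho$ a functorial lattice $\fM(\rho)\subset D(\rho)$, and proves that restriction to $G_{K_\infty}$ is fully faithful on crystalline representations. If $\fM(\rho)$ is $\fS_A$-free, as it is for $A=\cO$, then its matrix is integral, invertible away from $E$, and of type $\mu$. The cyclotomic character has matrix $pE/E(0)$.

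Put $\overline\mu_a=(\sum_{\kappa\mid j}\mu_{\kappa,a})_j\in\Z^J$. The reduction $\fM$ of such a free module to a finite $\F$-algebra then satisfies:
\begin{enumerate}
\item[(a)] The minors of $C$ of size $n-a+1$ are divisible by $u^{\overline\mu_a+\dots+\overline\mu_n}$, and $\det C$ is a unit times $u^{\overline\mu_1+\dots+\overline\mu_n}$.
\item[(b)] $(\tau-1)\fM\subset x\,\fM\otimes_{\fS_\F}\cR$. See \cite[20.10]{Bar23}.
\end{enumerate}
We call a lattice \emph{stable} if it satisfies (b).
\end{sub}

\begin{sub}\label{sub-resolution}
There is an $\cO$-flat projective $R^\mu_{\rb}$-scheme $\mathcal L^\mu$ whose structure map is an isomorphism after inverting $p$. For a finite $\cO$-algebra $A$, its $A$-points above $\rho_A$ form a set of projective $\fS_A$-lattices in $D(\rho_A)$. When $A$ is flat the only possible lattice is $\fM(\rho_A)$. See \cite[\S1]{Kis08} and \cite[16.5]{Bar23}.

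Any map from a flat complete local Noetherian $\cO$-algebra to a finite Artinian one factors through a finite flat $\cO$-algebra \cite[4.1.2]{Bar20}. So the points of $\mathcal L^\mu$ over finite $\F$-algebras satisfy (a) and (b).
\end{sub}

We use Liu's classification of crystalline lattices in the following form.

\begin{proposition}\label{prop-liu}
Let $A$ be finite flat over $\cO$, and suppose that $C$ and $C^*=E^{p-2}C^{-1}$ have entries in $\fS_A$. Then $C$ is the matrix of $\fM(\rho)$ for a crystalline $\rho$ if and only if there are a polynomial matrix $N$ of degree $<ep$ and a matrix $Z$ over $\operatorname{Fil}^pS_A$ such that
$$
\Theta=EC^{-1}(C'+u^{p-1}NC)
$$
has entries in $\fS_A$ and
\begin{equation}\label{eq-frob}
N+Z=\gamma\varphi(\Theta)+p^2\gamma^{p-2}u^{p(p-1)}\varphi(C^*)\varphi_{p-1}(Z)\varphi(C).
\end{equation}
The matrices $N$ and $Z$ are unique. Changing basis by $h$ replaces $N+Z$ with $\varphi(h)^{-1}(N+Z)\varphi(h)+p\varphi(h^{-1}h')$.
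\end{proposition}
\begin{proof}
Over $(W(k)\otimes A)[\frac1p][[u]]$ there is a unique connection satisfying $\nabla\varphi=pu^{p-1}\varphi\nabla$. Its matrix $\mathcal N$ in the basis $\varphi(\mathbf m)$ is the solution of the $u$-adically contracting equation
$$
\mathcal N=pu^{p-1}\varphi\big(C^{-1}(C'+\mathcal NC)\big).
$$
For $\mathcal N=u^{p-1}(N+Z)$ this equation is \eqref{eq-frob}. This proves the last two assertions.

If $C$ comes from a crystalline representation then $\mathcal N\in u^{p-1}\Mat(S_A)$ by \cite[4.7]{GLS14} or \cite[17.8]{Bar23}. Griffiths transversality says that $EC^{-1}(C'+\mathcal NC)$ has no pole along $E$. Neither does $EC^{-1}ZC$, so $\Theta$ is integral.

Conversely, suppose $N$ and $Z$ exist, and put $\mathcal M=\fM^\varphi\otimes S$. Then $\nabla$ preserves $\mathcal M$ and $E\nabla$ preserves $S\fM+\operatorname{Fil}^pS\cdot\mathcal M$. After a Tate twist, $\mathcal M$ is therefore a strongly divisible module of weight $p-2$, with this submodule as its filtration and with monodromy $-u\nabla$. By \cite[Theorem 2.3.5 and \S3]{Liu}, the $G_{K_\infty}$-representation of $\fM$ extends to a $G_K$-stable lattice in a semistable representation. It is crystalline because the monodromy vanishes at $u=0$.
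\end{proof}

\begin{lemma}\label{lem-restrict}
Let $\rb$ be upper triangular with diagonal characters satisfying $\chi_a/\chi_b\neq1,\omega$ for $a\neq b$. Then $\rb$ is the only extension of $\rb|_{G_{K_\infty}}$ to $G_K$.
\end{lemma}
\begin{proof}
Restriction to $G_{K_\infty}$ is injective on $H^1(G_K,\chi)$ for $\chi\neq\omega$ \cite[5.4.2]{GLS15}, and $G_{K_\infty}$ surjects onto the tame quotient of $G_K$. So if the constituents of $M$ are characters other than $1$ and $\omega$, then $M^{G_{K_\infty}}=0$ and restriction is injective on $H^1(G_K,M)$.

Another extension $\rho'$ has the same constituents as $\rb$. The first line $V_1$ of $\rb$ splits, over $G_{K_\infty}$, the step with quotient $\chi_1$ in a composition series of $\rho'$. This step therefore splits over $G_K$. The splitting is unique, so $V_1$ is stable under $\rho'$. By induction $\rho'$ and $\rb$ agree on the quotient by $V_1$. They now differ by a cocycle valued in $\operatorname{Hom}(\F^n/V_1,V_1)$ which vanishes on $G_{K_\infty}$, and any such cocycle is zero.
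\end{proof}

\section{Lattices modulo $p$}

\begin{sub}\label{sub-rankone}
Let $\chi:G_K\to\F^\times$ be a character. Every lattice in $D(\chi)$ has a generator with $m=\varphi(m)\alpha u^d$, for some $\alpha\in(k\otimes\F)^\times$ and $d\in\Z^J$. We call $d$ its \emph{exponent}. Multiplying the lattice by $u^l$ subtracts $(F-1)l$ from $d$. The class of $d$ modulo $F-1$ is equivalent to the restriction of $\chi$ to inertia, and $\chi$ has a crystalline lift with any weights $d_\kappa$ satisfying $\sum_{\kappa\mid j}d_\kappa=d_j$.

Solving the equation for $m$ shows that $m$ is a constant multiple of $u^{-\widehat d}$ times a basis of $\chi$. Since $\tau$ is wild,
\begin{equation}\label{eq-taurankone}
\tau(m)=\epsilon^{-\widehat d}m.
\end{equation}
\end{sub}

\begin{definition}
Let $\rb$ be upper triangular and let $\fM\subset D(\rb)$ be a lattice. Its \emph{exponents} $\nu_1,\dots,\nu_n$ are those of its graded pieces. We use bases $m_1,\dots,m_n$ adapted to the flag and lifting generators as in~\ref{sub-rankone}. Write $(\tau-1)m_b=\sum_{a\leq b}t_{ab}m_a$. We say $\fM$ is \emph{regular} if it is stable and each $t_{a,a+1}/x$ is a unit in $\cR$.
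\end{definition}

Let $\overline{\cR}$ be the quotient of $\cR$ by its radical. For stable $\fM$, the operator $(\tau-1)/x$ induces an endomorphism of $\fM\otimes\overline{\cR}$. It is nilpotent by \eqref{eq-taurankone}, because $e\geq2$, and $\fM$ is regular exactly when it is regular nilpotent. Stability passes to subquotients and intersections. Stability and regularity are both preserved by tensoring with a lattice of rank one.

\begin{lemma}\label{lem-minimal}
Let $\fM$ be regular and effective. Let $\fM'$ be stable with $u^s\fM'\subset\fM'^\varphi$, where $s\geq0$ and $s+\nu_n(\fM)\leq p-2$. Then $\fM\subset\fM'$.
\end{lemma}
\begin{proof}
The lattice $\fM''=\fM\cap\fM'$ is stable and satisfies $u^s\fM''\subset\fM''^\varphi$. Its last graded piece is $u^l$ times that of $\fM$, for some $l\geq0$. Hence $\nu_n(\fM)-(F-1)l\geq-s$. This gives $l\leq\frac{p-2}{p-1}$, so $l=0$. The image of $\fM''\otimes\overline{\cR}$ in $\fM\otimes\overline{\cR}$ thus contains a cyclic vector for $(\tau-1)/x$. It is also stable under this operator, so it is everything. Nakayama's lemma gives $\fM''=\fM$.
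\end{proof}

\begin{lemma}\label{lem-ordinary}
Let $\rho$ be crystalline and upper triangular over $\cO$. Suppose that its $a$-th diagonal character has weights $\mu_{\kappa,a}\geq0$, decreasing in $a$. Then the reduction $\fM$ of $\fM(\rho)$ has exponents $\overline\mu_a$, and $u^{\overline\mu_b}$ divides $C_{ab}$.
\end{lemma}
\begin{proof}
By functoriality, the $a$-th step of the flag in $\fM$ contains the reduction of the lattice attached to the $a$-th step of $\rho$. Taking determinants gives $\sum_{b\leq a}(\nu_b-\overline\mu_b)=(F-1)l$ with $l\geq0$. The left side is $\leq0$ by~\ref{sub-kisin}(a), so $l=0$. For the last claim, apply (a) to the minor with rows $a,b+1,\dots,n$ and columns $b,\dots,n$.
\end{proof}

We next consider extensions of the trivial character by $\chi\neq1,\omega$. There is a unique $\ell\in[0,p-1]^J$, not identically $p-1$, such that $D(\chi)$ has a lattice of exponent $d=\ell+e$. Fix its generator $m_1$. In an extension, an effective lattice with exponents $(d,0)$ has a basis with
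$$
m_1=\varphi(m_1)\alpha u^d,\qquad m_2=\varphi(m_1)b+\varphi(m_2),\qquad b=\Big(\sum_ib_{j,i}u^i\Big)_j\in\fS_\F.
$$

\begin{lemma}\label{lem-ranktwo}
Every $z\in H^1(G_K,\chi)$ admits a stable effective lattice with exponents $(d,0)$. For any such lattice, $b_{j,i}=0$ when $1\leq i\leq\ell_j$. If $\ell_j\leq p-2$ then $b_{j,\ell_j+1}$ is a non-zero linear form in $z$. If none of these forms vanishes at $z$ then the lattice is regular.
\end{lemma}
\begin{proof}
Lift $\chi$ to a crystalline character with weight $\ell_j+1$ at one $\kappa\mid j$ and weight $1$ at the others. Since $H^2(G_K,\chi)=0$ the class $z$ lifts. The lift is crystalline because $H^1_f$ and $H^1$ both have dimension $ef$. Lemma~\ref{lem-ordinary} provides the lattice.

Write $\tau m_2=m_2+tm_1$. Applying $\tau-1$ to the equation for $m_2$ gives
$$
\alpha u^dt-\varphi(t)=\sum_ib_i(\epsilon^{i-F\widehat d}-1)u^i.
$$
Stability says $v(t)\geq\delta+1$. So the two terms on the left have valuations at least $p\delta+\ell+1$ and $p\delta+p$. On the right, a non-zero term has valuation $p\delta+i$ if $p\nmid i$, and at least $p^2\delta>p\delta+p$ if $p\mid i$. This proves the vanishing of the $b_{j,i}$. If $\ell_j\leq p-2$ it also shows that $t/x$ is a unit at $j$ exactly when $b_{j,\ell_j+1}\neq0$. If $\ell_j=p-1$ it shows that $t/x$ is a unit at $j$ whenever it is a unit at $j-1$. The claim about regularity follows.

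Put $\Phi(w)=\alpha u^dw-\varphi(w)$. Then $H^1(G_{K_\infty},\chi)$ is the cokernel of $\Phi$ on $\fS_\F[\frac1u]$, and $z$ restricts to the class of $b$. If $w$ has a pole then so does $\Phi(w)$, so $\fS_\F/\Phi\fS_\F$ embeds in this cokernel. It has dimension $\sum d_j$, since $\Phi$ is injective and maps $u^l\fS_\F$ onto $u^{l+d}\fS_\F$ for large $l$. As $d_j\geq\ell_j+2$, the coefficients $b_{j,i}$ with $1\leq i\leq\min(\ell_j+1,p-1)$ are independent linear forms on it. Those with $i\leq\ell_j$ cut out a subspace of dimension $ef$. Restriction embeds $H^1(G_K,\chi)$ into this subspace, and so maps onto it.
\end{proof}

Call $z$ \emph{maximally ramified} if none of the forms in Lemma~\ref{lem-ranktwo} vanishes at $z$. For a tr\`es ramifi\'ee class in $H^1(G_K,\omega)$ we set $\ell=(p-1,\dots,p-1)$.

\begin{proposition}\label{prop-compare}
Let $\rb$ be two-dimensional, with maximally ramified or tr\`es ramifi\'ee extension class. Let $\fM'\subset D(\rb)$ be stable and effective with exponents $\nu_1,\nu_2$, where $\nu_2\leq e(p-2)$. Then
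$$
\nu_1-\nu_2=\ell+e+(F-1)l
$$
for some $l\in\Z_{\geq0}^J$.
\end{proposition}
\begin{proof}
Twist so that the second graded piece of $\fM'$ is trivial. Then $u^{\nu_2}\fM'\subset\fM'^\varphi$.

We claim that there is a regular effective lattice $\fM$ with exponents $(\ell+e,0)$. In the maximally ramified case this is Lemma~\ref{lem-ranktwo}. A tr\`es ramifi\'ee class is the sum of a peu ramifi\'ee class $z_0$ and a non-zero multiple of the Kummer class of $\pi$. The class $z_0$ lifts to a crystalline extension by the cyclotomic character. So it has a stable effective lattice with exponents $(e,0)$. The Kummer cocycle vanishes on $G_{K_\infty}$ and is non-zero at $\tau$. Adding it leaves the $\varphi$-module unchanged and adds to $t$ an element of valuation $\widehat e=\delta$. Replacing $m_1$ by $u^{-1}m_1$ now gives $\fM$.

Since $\nu_2\leq(p-1)(e-1)+p-2$, Lemma~\ref{lem-minimal} applies to $u^{1-e}\fM'$ with $s=p-2$. Thus $m_2=m_2'+wm_1'$ with $w\in u^{1-e}\fS_\F$. By \eqref{eq-taurankone},
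$$
(\tau-1)(wm_1')\in u^{1-e}(\epsilon-1)\cR m_1'=x\cR m_1'.
$$
Hence $tm_1=(\tau-1)m_2$ lies in $x\cR m_1'$. As $t/x$ is a unit, $m_1$ is a unit times $u^lm_1'$ with $l\geq0$. Comparing exponents finishes the proof.
\end{proof}

\begin{definition}\label{def-maxram}
Let $\sigma$ be a tuple of small partitions. An upper triangular $\rb$ with diagonal characters $\chi_1,\dots,\chi_n$ is \emph{maximally ramified of weight $\sigma$} if:
\begin{itemize}
\item $D(\chi_a)$ has a lattice of exponent $(\sigma_{j,a}+e(n-a))_j$;
\item $\chi_a/\chi_b\neq1,\omega$ for $a\neq b$;
\item each extension class in $H^1(G_K,\chi_a/\chi_{a+1})$ is maximally ramified.
\end{itemize}
\end{definition}

\begin{sub}\label{sub-M0}
Until the end of Section~\ref{sec-model} fix $\rb$, $\sigma$ and $\mu$ as in Theorem~\ref{thmA}, and write $R=R^\mu_{\rb}$. Lifting one extension at a time, as in Lemma~\ref{lem-ranktwo}, produces an upper triangular crystalline lift of Hodge type $\widetilde\sigma$. Let $\fM_0$ be the reduction of its lattice, with adapted basis $\overline{\mathbf m}$ and matrix $\overline C$. By Lemma~\ref{lem-ordinary} it has exponents $\sigma+e\eta$, and Lemma~\ref{lem-ranktwo} applies to a twist of each rank two subquotient. So $\fM_0$ is regular.
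\end{sub}

\begin{proposition}\label{prop-rigid}
The map $\mathcal L^\mu\to\operatorname{Spec}R$ is an isomorphism. If $R\neq0$ then the universal lattice $\fM_R$ reduces to $\fM_0$.
\end{proposition}
\begin{proof}
Let $\fM$ be a point of the closed fibre over a finite extension of $\F$. Lemma~\ref{lem-minimal} with $s=0$ shows that it contains $\fM_0$. Their determinants have the same exponent, by~\ref{sub-kisin}(a) and the equality $|\sigma_j|=\sum_{\kappa\mid j}|\lambda_\kappa|$. As $F-1$ is injective, $\fM=\fM_0$.

Now let $\fM\subset D(\rb)[\varepsilon]$ be a tangent vector to the fibre. Then $\fM\cap D(\rb)$ is stable and effective, so it contains $\fM_0$. Nakayama's lemma gives $\fM=\fM_0[\varepsilon]$. The closed fibre is thus empty or a reduced $\F$-point, and our projective map is a closed immersion. It is an isomorphism after inverting $p$ and $R$ is flat, so it is an isomorphism.
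\end{proof}

\section{Cyclic vectors}

\begin{lemma}\label{lem-Nbar}
There is a unique matrix $\overline N$ over $\fS_\F$ of degree $<ep$ such that
$$
\overline\Theta=u^e\overline C^{-1}(\overline C'+u^{p-1}\overline N\,\overline C)
$$
is integral and $\overline N\equiv\gamma\varphi(\overline\Theta)$ modulo $u^{ep}$. It is upper triangular.
\end{lemma}
\begin{proof}
For existence, apply Proposition~\ref{prop-liu} to the lift in~\ref{sub-M0}. Let $X$ be either the difference of two solutions or the strictly lower triangular part of one solution. Suppose $X\neq0$, and choose $X_{ab}\neq0$ with $b-a$ minimal. As $\overline C$ is upper triangular, the element $\xi=u^{e+p-1}X_{ab}\overline C_{bb}/\overline C_{aa}$ is the $(a,b)$ entry of the difference of the two matrices $\overline\Theta$, or of $\overline\Theta$ itself. So $\xi$ is integral and $X_{ab}\equiv\gamma\varphi(\xi)$ modulo $u^{ep}$.

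If $X_{ab}$ vanished at some $j$ it would vanish at $j+1$. Hence it is non-zero at every $j$, and $X_{ab}=\gamma'\varphi(\xi)$ for a unit $\gamma'\equiv\gamma$ modulo $u$. The vector $u\xi\,m_a\otimes m_b^{-1}$ of $D(\chi_a/\chi_b)$ then has matrix $\gamma'u^e$. Comparing with~\ref{sub-kisin} gives $\chi_a/\chi_b=\omega$, so $a=b$. But then $v(u\xi)=e+Fv(u\xi)$, which is impossible for integral $\xi$.
\end{proof}

Put $\nabla=\frac d{du}+u^{p-1}\overline N$. Let $\overline y$ be the last column of $\overline C$, so that $m_n=\varphi(\overline{\mathbf m})\overline y$.

\begin{proposition}\label{prop-cyclic}
We have $\overline C=U(\overline y,\overline N)\overline g$ with $\overline g\in\GL_n(\fS_\F)$. Moreover, $\overline y$ has vanishing sequence $o=\sigma+\eta$.
\end{proposition}
\begin{proof}
The operator $E\nabla$ acts on $\fM_0$ with the upper triangular matrix $\overline\Theta$. Its diagonal vanishes modulo $u$ since $e\geq2$. In the notation of Lemma~\ref{lem-ranktwo}, with $\ell=\sigma_a-\sigma_{a+1}$, its $(a,a+1)$ entry is $\alpha^{-1}u^{-\ell}(b'+u^{p-1}w)$ for some integral $w$. Modulo $u$ this is the unit $\alpha^{-1}(\ell+1)b_{\ell+1}$. So $m_n$ is a cyclic vector. From
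\begin{equation}\label{eq-theta}
E\nabla(E^i\nabla^iy)=E^{i+1}\nabla^{i+1}y+iE'\,E^i\nabla^iy
\end{equation}
we see that the $E^i\nabla^im_n$ with $i<n$ are a basis of $\fM_0$. This is the first claim.

The same holds in each quotient of $\fM_0$ by a step of the flag. Taking determinants, the Wronskian of $(\overline y_a,\dots,\overline y_n)$ has order $\sigma_a+\dots+\sigma_n$. Suppose inductively that $(\overline y_{a+1},\dots,\overline y_n)$ has vanishing sequence $(o_{a+1},\dots,o_n)$. Subtract a constant combination of these entries from $\overline y_a$, so that its order $d$ is different from $o_{a+1},\dots,o_n$. The inequality in Lemma~\ref{lem-vand} gives $\min(d,p)\leq o_a$. So $d<p$, and the equality in that lemma gives $d=o_a$.
\end{proof}

\section{The local model}\label{sec-model}

\begin{theorem}\label{thm-model}
There is a power series ring $\mathcal A$ over $\cO$, and a pair $(y,\nabla)$ over $\mathcal A$ lifting $(\overline y,\frac{d}{du}+u^{p-1}\overline N)$, with the following properties. The coefficients of $y$ in degrees $<p$ are, up to adding constants, part of a system of coordinates. If $B$ is the largest flat quotient of $\mathcal A$ satisfying the Schubert conditions, then
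$$
R[[t_1,\dots,t_a]]\cong B[[t'_1,\dots,t'_{n^2}]]
$$
for some $a$.
\end{theorem}
\begin{proof}
All coefficient rings in this proof are local with residue field $\F$.

\emph{Step 1: solving for the connection.} Let $\mathcal Z(A)$ be the set of $(y,g)\in\fS_A^n\times\GL_n(\fS_A)$ lifting $(\overline y,\overline g)$. Define $\overline Z$ by $\overline N+\overline Z=\gamma\varphi(\overline\Theta)$. For any lifts $N,Z$ of $\overline N,\overline Z$ put
$$
C=U(y,N)g.
$$
Define $\Theta$ and $C^*$ as the quotients, under Weierstrass division by $\det C$, of $E\operatorname{adj}(C)(C'+u^{p-1}NC)$ and $E^{p-2}\operatorname{adj}(C)$. Then \eqref{eq-frob} makes sense for all $(y,g,N,Z)$. We claim that for each $(y,g)$ it has exactly one solution $(N,Z)$ lifting $(\overline N,\overline Z)$.

By induction along small extensions, it suffices to show that the linearisation of \eqref{eq-frob} in $(N,Z)$ at the closed point is bijective. The last term of \eqref{eq-frob} is divisible by $p$, so this linearisation is
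$$
\dot N+\dot Z\longmapsto\dot N+\dot Z-\gamma\varphi(\dot\Theta).
$$
To compute $\dot\Theta$, work over $\F[\varepsilon]$ with $y=\overline y$, $g=\overline g$ and $N=\overline N+\varepsilon\dot N$. After a constant change of basis, Lemma~\ref{lem-vand} gives $(u^i\nabla^iy)_{i<n}=\operatorname{diag}(u^{o_a})P$ with $P$ invertible. It also gives
$$
u^n\nabla^ny=\sum_{i<n}q_i\,u^i\nabla^iy
$$
with integral $q_i$. Suppose $u^l$ divides $\dot N$. Then the variation of each $u^i\nabla^iy$ is divisible by $u^{p+l}$. As $o_a\leq p-2$, each $\dot q_i$ is divisible by $u^{l+2}$. By \eqref{eq-theta}, the matrix of $E\nabla$ on the columns of $U$ is integral and depends on $N$ only through the entries $u^{(e-1)(n-i)}q_i$. So $u^{l+2}$ divides $\dot\Theta$. Hence $\dot N+\dot Z\mapsto\gamma\varphi(\dot\Theta)$ is nilpotent, which proves the claim. From now on $N$, $Z$ and $C$ are functions on $\mathcal Z$.

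\emph{Step 2: finite flat points.} Let $\mathcal D(A)$ be the set of triples consisting of a map $R\to A$, a basis $\mathbf m$ of $\fM_R\otimes_RA$ lifting $\overline{\mathbf m}$, and a vector $w\in\fM_R\otimes_RA$ lifting $m_n$. Let $A$ be finite flat. Given a triple, let $C$ be the matrix of $\mathbf m$ and write $w=\varphi(\mathbf m)y$. The matrices $N,Z$ from Proposition~\ref{prop-liu} lift $\overline N,\overline Z$ by Lemma~\ref{lem-Nbar}. As $\Theta$ is integral, the columns of $U(y,N)$ lie in the span of those of $C$. By Proposition~\ref{prop-cyclic} we get $C=U(y,N)g$ with $g$ lifting $\overline g$. This defines a map
$$
\mathcal D(A)\longrightarrow\mathcal Z(A)
$$
compatible with the functions $N$, $Z$ and $C$. By Lemma~\ref{lem-criterion} its image satisfies the Schubert conditions.

Conversely, let $(y,g)\in\mathcal Z(A)$ satisfy the Schubert conditions. Lemma~\ref{lem-criterion} shows that $C$ has type $\mu$ and that the divisions defining $\Theta$ and $C^*$ are exact. By Proposition~\ref{prop-liu}, $C$ comes from a crystalline representation of Hodge type $\mu$. Its reduction agrees with $\rb$ on $G_{K_\infty}$, and so equals $\rb$ by Lemma~\ref{lem-restrict}. The fibre of our map over $(y,g)$ is therefore the set of bases of this representation lifting the standard basis of $\rb$.

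If $R=0$, this shows that no finite flat point of $\mathcal Z$ satisfies the Schubert conditions. The ring $B$ defined below is then zero too, so we may assume $R\neq0$.

\emph{Step 3: cutting down to finitely many variables.} By~\ref{sub-resolution}, each point of $\mathcal D$ over an Artinian ring lifts to a finite flat algebra surjecting onto that ring. Two such lifts are dominated by their fibre product. So $\mathcal D\to\mathcal Z$ extends uniquely to Artinian coefficients.

Fix a point of $\mathcal Z(\cO)$, and let $\mathcal Z_0=\operatorname{Spf}\mathcal A$ be the subfunctor of those $(y,g)$ which agree with it in degrees $\geq ep$. This defines $\mathcal A$, its pair and $B$. Let $\mathcal D_0$ be the preimage of $\mathcal Z_0$. We claim that $\mathcal D_0\to\operatorname{Spf}R$ is formally smooth.

The map $\mathcal D\to\operatorname{Spf}R$ is formally smooth. So it is enough to obtain each tangent vector $(\dot y,\dot g)$ of $\mathcal Z$ divisible by $u^{ep}$ by varying only $\mathbf m$ and $w$. Let $\dot C$ be the variation of $U(y,\overline N)g$, which is divisible by $u^{ep}$. Since $u^{e(p-2)}\overline C^{-1}$ is integral, successive approximation solves
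$$
\dot C=\overline C\dot h-\varphi(\dot h)\overline C
$$
with $\dot h$ divisible by $u^e$. Change basis by $1+\varepsilon\dot h$. This leaves $N$ unchanged by Proposition~\ref{prop-liu}, because $\varphi(\dot h)=0$ in $S_\F$. The vector with coordinates $\overline y+\varepsilon\dot y$ lies in the lattice, because $\overline C^{-1}\dot y$ and $\overline C^{-1}\dot C$ are integral. Taking it as $w$ gives the required tangent vector.

A tangent vector to $\mathcal D$ which vanishes in both $\operatorname{Spf}R$ and $\mathcal Z$ has $\dot C=0$ and $\dot y=0$. It therefore comes from an endomorphism of $\fM_0$. So $\mathcal D_0$ has finite dimensional tangent space. It commutes with fibre products, and we conclude that $\mathcal D_0=\operatorname{Spf}R[[t_1,\dots,t_a]]$.

\emph{Step 4: conclusion.} Over the Artinian quotients of $B$, the matrix $C$ defines compatible \'etale $\varphi$-modules. These give a representation of $G_{K_\infty}$ on a free $B$-module. Choose a basis lifting that of $\rb$. Step 2 now identifies $\mathcal D_0(A)$ with the $A$-points of $B[[t_1',\dots,t'_{n^2}]]$, naturally in finite flat $A$. Both rings in the theorem are flat, so the first paragraph of Step 3 extends this identification and its inverse to Artinian $A$. Hence the rings are isomorphic.
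\end{proof}

\begin{proof}[Proof of Theorem~\ref{thmA}]
Normalise the pair in Theorem~\ref{thm-model}. Its lower coefficients vanish at the closed point and are part of a system of coordinates. So $\mathcal A=\Lambda[[s]]$, and Theorem~\ref{thm-degree} gives (1) together with the criterion for non-vanishing. Proposition~\ref{prop-gauge}, applied before normalising, gives (2).

For (3) take $\pi_j$ to be any $\pi_\kappa$ with $\kappa\mid j$. Tameness makes the residues $z_\kappa$ distinct. After an affine change of variable, each factor of the scheme $\overline Y$ in Proposition~\ref{prop-split} is an intersection of Schubert varieties osculating at $0$, $1$ and $\infty$. It is the fibre at $p$ of a $\Z$-scheme of finite type which depends only on the partitions. Schubert varieties osculating at distinct real points meet transversally \cite{MTV}. So this scheme is \'etale over $\mathbb{Q}$, and hence \'etale at all large $p$. Proposition~\ref{prop-split} then applies after enlarging $\F$.
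\end{proof}

\section{Cycle identities}

\begin{sub}\label{sub-EG}
We use the following results from \cite[4.8.14, 5.5.12, 6.5.1]{EG}, over $\overline{\F}_p$. The stack $\cX^\mu\otimes\F$ is supported on a union of irreducible components of the reduced Emerton--Gee stack, and has versal rings $R^\mu_{\rb}/\varpi$. Each component has a dense open substack $\mathcal U$, meeting no other component, whose points have a unique stable full flag. The graded characters $\chi_a$ have fixed restrictions to inertia. The indices $1,\dots,n$ are divided into intervals, which we call blocks. Inside a block $\chi_a/\chi_{a+1}=\omega$ and the extension is tr\`es ramifi\'ee. The unramified twists of the different blocks vary independently, in the sense that they define a dominant map from $\mathcal U$ to a torus.

The component is determined by its blocks and its characters of inertia. For small $\sigma$, the component $\cX_\sigma$ is the one whose blocks have size one and whose characters are as in Definition~\ref{def-maxram}.
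\end{sub}

\begin{lemma}\label{lem-goodpoint}
Every non-empty open substack of $\mathcal U$ contains a point with the following properties. If $a$ and $b$ lie in different blocks then $\chi_a/\chi_b\neq1,\omega$. If $a$ and $a+1$ lie in different blocks then their extension class is maximally ramified.
\end{lemma}
\begin{proof}
Dominance provides a point with the first property. Consider the scheme of block upper triangular representations with the same diagonal blocks. Every constituent $\chi$ of the part above the diagonal blocks has $H^2(G_K,\chi)=0$. So this scheme is an iterated affine bundle, and it surjects onto the product of the groups $H^1(G_K,\chi_a/\chi_{a+1})$ between blocks. The preimage of our open substack and the locus of maximally ramified classes are non-empty open subsets of it. As the scheme is irreducible, they meet.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thmB}]
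Take a component of $\cX^\mu\otimes\F$, and a point $\rb$ on it as in Lemma~\ref{lem-goodpoint}. After enlarging $\cO$, it has a crystalline lift of Hodge type $\mu$. Let $\nu_a$ be the exponents of the resulting lattice. By~\ref{sub-kisin}(a) we have $0\leq\nu_a\leq\overline\mu_1\leq e(p-2)$. Applying Proposition~\ref{prop-compare} to each rank two subquotient gives
$$
\nu_a-\nu_{a+1}=\ell_a+e+(F-1)l_a,\qquad l_a\geq0.
$$
Our hypothesis gives $\nu_1-\nu_n-e(n-1)\leq p-n-1$. Summing over $a$ and applying $(F-1)^{-1}$, we find
$$
\sum_a(\widehat\ell_a+l_a)<1.
$$
All terms are non-negative, so every $l_a=0$. No extension is tr\`es ramifi\'ee, since that would give $\widehat\ell_a=1$. Hence $\nu=\sigma+e\eta$ for partitions $\sigma_j$ with
$$
\sigma_{j,1}\leq\sum_{\kappa\mid j}\lambda_{\kappa,1},\qquad|\sigma_j|=\sum_{\kappa\mid j}|\lambda_\kappa|,
$$
and our component is $\cX_\sigma$.

Every $\sigma$ with $c_\sigma\neq0$ satisfies these two conditions. Distinct such $\sigma$ give distinct components, because the characters determine the differences $\sigma_{j,a}-\sigma_{j,a+1}$ and the sizes are fixed. For each of them, choose a maximally ramified $\rb$ on $\cX_\sigma$ which lies on no other component. The multiplicity of $\cX_\sigma$ in $\cX^\mu\otimes\F$ can be computed on the versal ring at $\rb$, and Theorem~\ref{thmA} shows that it is $c_\sigma$.
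\end{proof}

\begin{proof}[Proof of Corollary~\ref{corC}]
Applied to $\widetilde\sigma$, Theorem~\ref{thmB} gives $[\cX^{\widetilde\sigma}\otimes\F]=[\cX_\sigma]$. This proves (2). Pulling back both identities to the versal ring at $\rb$, as in \cite[\S8.3]{EG}, proves (1). Versal rings preserve the multiplicities of components, which proves (3).
\end{proof}

\end{document}
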